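# Five and nine minimal tori in three-spheres without curvature assumptions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove White's conjecture that a Riemannian three-sphere contains five embedded minimal tori for every metric that has no degenerate stable minimal sphere. We also prove his conjecture that a generic metric admits nine. Previously the first statement required positive Ricci curvature, and the second required it in addition to bumpiness.

## 1. Introduction

Metrics are smooth, and minimal surfaces are closed and embedded. A minimal surface is *degenerate* if it has a nonzero Jacobi field.

White [W1, W2] conjectured that every Riemannian $S^3$ contains five minimal tori, and that a generic one contains nine. He proved this near the round metric, and he found one torus whenever $\mathrm{Ric}>0$. The best previous results are the following.

- Chu and Li [CL] found five tori when $\mathrm{Ric}>0$.
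- X. Li and Z. Wang [LW] found nine, of indices $5,6,6,7,7,7,8,8,9$, when $\mathrm{Ric}>0$ and the metric is bumpy.
- Chu, Li and Wang [CLW] extended the method to higher genus, again for $\mathrm{Ric}>0$.

For minimal spheres, Wang and Zhou removed the curvature assumption: there are four for bumpy metrics [WZ1] and two for all metrics [WZ2]. To our knowledge, not even one minimal torus was known to exist for a general bumpy metric on $S^3$.

**Theorem A.** *Let $g$ be a metric on $S^3$ with no degenerate stable minimal sphere.*

*(i) There are at least five minimal tori. More precisely, either there are infinitely many, or there are minimal tori $T_5,\dots,T_9$ of strictly increasing area with*
$$\operatorname{index}T_k\le k\le \operatorname{index}T_k+\operatorname{nullity}T_k .$$

*(ii) If all minimal tori are nondegenerate, there are at least $1,2,3,2,1$ of index $5,6,7,8,9$ respectively.*

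**Theorem B.** *Let $B$ be a compact Riemannian three-ball whose boundary is a strictly stable minimal sphere. If $B$ contains no degenerate stable minimal sphere, then (i) and (ii) hold for the minimal tori in the interior of $B$.*

**Corollary.** *Every bumpy metric on $S^3$ has at least nine minimal tori, and at least eighteen if it has a stable minimal sphere. The metrics with at least nine minimal tori contain an open dense set.*

The last assertion holds because bumpy metrics are dense [W2, W5] and nondegenerate tori persist under perturbation.

Theorem A contains the quoted existence theorems of [CL] and [LW], since $\mathrm{Ric}>0$ excludes stable spheres. When the number of tori is finite, it also gives the bound $\operatorname{index}\le 9$ conjectured in [CL]. We do not settle White's conjecture for metrics that have a degenerate stable sphere.

**Method.** The obstacle to removing $\mathrm{Ric}>0$ is that min-max tori can collapse onto a multiple of a stable sphere. We cut along an innermost stable sphere and close up the resulting ball with a long, slowly narrowing tube. Long cylinders were introduced by Song [So] and used for spheres in [WZ1].

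The new point is that a nine-parameter family of genus at most one fits into these closed manifolds with area bounded *independently of the length of the tube* (Lemma 6.2). Minimal surfaces of bounded area stay in the original ball. It then suffices to count tori when there are no stable spheres below an area threshold, which we do in §§3–5.

## 2. Families and quoted results

Homology has $\mathbb Z_2$ coefficients unless stated otherwise, and $|\Sigma|$ denotes area.

A *singular surface* is a closed set $\Sigma\subset S^3$ of finite area that either has area zero or is a smooth embedded surface outside a finite set. Its *genus* is the supremum of the genera of compact subsurfaces of its smooth part, and is $0$ if $|\Sigma|=0$. Parity of crossings divides $S^3\setminus\Sigma$ into two open *sides*, one of which is empty if $|\Sigma|=0$.

A *family* on a compact metrizable space $X$ consists of singular surfaces $\Sigma_x$ such that:

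- **(F1)** $|\Sigma_x|$ is continuous.
- **(F2)** $\{(x,p):p\in\Sigma_x\}$ is closed.
- **(F3)** There is $N$ such that, whenever $|\Sigma_{x_0}|>0$, there is a set $P(x_0)\subset\Sigma_{x_0}$ of at most $N$ points off which $\Sigma_{x_0}$ is smooth and $\Sigma_x\to\Sigma_{x_0}$ locally smoothly as $x\to x_0$.

These are the Simon–Smith families of [CL, Definition 2.4]. They are continuous as varifolds and as mod 2 cycles, that is, in the $\mathbf F$-metric [CL, Proposition 2.8]. They can be pulled back by continuous maps and pasted over finite closed covers. A *homotopy* is a family on $X\times[0,1]$.

Compact sets on opposite sides of $\Sigma_{x_0}$ remain on opposite sides of nearby $\Sigma_x$. The choice of a side defines a double cover of $X$, whose class we denote by $\lambda\in H^1(X)$.

For a smooth connected closed surface $\Gamma=\partial\Omega_\Gamma$, let $\mathcal N_\delta(\Gamma)$ be the set of $\Sigma$ with $|\Sigma|<|\Gamma|+\delta$ that have a side $\Omega$ with $\operatorname{vol}(\Omega\triangle\Omega_\Gamma)<\delta$. Flat convergence without loss of mass implies varifold convergence. So these sets form a basis of $\mathbf F$-neighbourhoods of $\Gamma$.

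An *isotopy* replaces $\Sigma_x$ by $\varphi(x,1)(\Sigma_x)$, where $\varphi:X\times[0,1]\to\mathrm{Diff}(S^3)$ is continuous and $\varphi(\cdot,0)=\mathrm{id}$. Isotopies extend from subpolyhedra. The *width* is the infimum of $\max_x|\Sigma_x|$ over isotopies.

Let $\mathcal W_{L,\gamma}$ be the set of varifolds $\sum m_j\Gamma_j$ of mass $L$, where the $\Gamma_j$ are disjoint connected minimal surfaces and $\sum m_j\operatorname{genus}\Gamma_j\le\gamma$.

We use the following results. In (M1)–(M3), $X$ is a compact polyhedron, identified with a subcomplex of a subdivided cube $[0,1]^m$. None of (M1)–(M5) assumes a curvature condition.

**(M1)** ([CL, Theorems 2.16, 2.21], building on [Ke, WZ1].) If a family of genus $\le\gamma$ has width $L>0$, then $\mathcal W_{L,\gamma}$ has an element whose unstable components have multiplicity one. The same holds for the width under isotopies trivial on a subcomplex, provided it exceeds all areas on that subcomplex.

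**(M2)** ([CL, Theorem 3.5].) Suppose a family of genus $\le1$ has width $L>0$, and $\mathcal W_{L,1}$ consists of finitely many connected multiplicity-one surfaces $\Gamma_j$. For every $\delta>0$ there are $\eta>0$ and an isotopic family whose members of area $\ge L-\eta$ lie in $\bigcup_j\mathcal N_\delta(\Gamma_j)$.

**(M3)** ([CL, Proposition 8.1].) Given a compact set $\mathcal S$ of smooth embedded spheres, $\varepsilon>0$, $m$ and $N$, there is $\delta>0$ with the following property. A family of genus $\le1$ lying within $\mathbf F$-distance $\delta$ of $\mathcal S$ has a homotopy with $|\Sigma_{x,t}|\le|\Sigma_x|+\varepsilon$, whose genus is nonincreasing in $t$ and is zero at $t=1$.

**(M4)** ([W3], [MN, Theorem 6.1].) Let $\Gamma$ be a nondegenerate minimal surface of index $k$. There is a smooth family of diffeomorphisms $F_v$, with $v$ in the closed unit disc $D^k$ and $F_0=\mathrm{id}$, such that $v\mapsto|F_v\Gamma|$ has negative definite Hessian and is maximal at $0$. Moreover $\max_v|F_v\Sigma|\ge|\Gamma|$ for all $\Sigma$ sufficiently flat-close to $\Gamma$.

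**(M5)** (Compactness; see [CL, Lemma 6.2].) Let $g_i\to g$ smoothly, and let $\Gamma_i$ be connected $g_i$-minimal surfaces of bounded area and genus $\le\gamma$. A subsequence converges as varifolds to $m\Gamma$, with $\Gamma$ connected and minimal and $m\operatorname{genus}\Gamma\le\gamma$. If $m=1$ the convergence is smooth. If $m>1$ then $\Gamma$ is stable and degenerate.

**(M6)** ([Nu].) In the unit round $S^3$, a family on a polyhedron with $\lambda^5\ne0$ has a member of area at least $2\pi^2$.

## 3. Markings and a family of quadrics

The markings defined here formalize the linking argument of [CL, §10].

**Lemma 3.1.** *If $\Sigma$ has genus $\gamma\le1$, the linking pairing between integral 1-cycles on its two sides has rank $\gamma$.*

*Proof.* We may assume $|\Sigma|>0$. Given finitely many cycles, choose small disjoint balls around the singular points that miss the cycles and have boundaries transverse to $\Sigma$. Replace $\Sigma$ inside them by disjoint discs. The result is a smooth closed surface of total genus $\le\gamma$ that separates the cycles in the same way. By Alexander duality and Mayer–Vietoris, each of its sides has first Betti number $\le\gamma$. So the rank is at most $\gamma$.

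If $\gamma=1$, the smooth part contains two circles $a,b$ crossing once. Their push-offs satisfy $\mathrm{lk}(a^+,b^-)-\mathrm{lk}(a^-,b^+)=\pm1$, so the pairing is nonzero. ∎

A *marking* of a genus one $\Sigma$ is a class of pairs $(a,b)$ of cycles on opposite sides with $\mathrm{lk}(a,b)>0$. Two pairs $(a,b)$ and $(a',b')$ are equivalent if $a,a'$ lie on the same side and $\mathrm{lk}(a,b')>0$. There are four markings. The group $G\cong\mathbb Z_2^2$ generated by $(a,b)\mapsto(b,a)$ and $(a,b)\mapsto(-a,-b)$ permutes them simply transitively.

For a family of genus $\le1$, the set $X^1$ of genus one parameters is open. The markings form a principal $G$-bundle over $X^1$, with local sections given by fixed pairs $(a,b)$.

A *marked family* is a family of genus $\le1$, together with a principal $G$-bundle $E\to X$ and an isomorphism of $E|_{X^1}$ with the bundle of markings. This structure extends along any homotopy whose genus is nonincreasing in $t$, because the genus one set of such a homotopy deformation retracts to $X^1\times\{0\}$.

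**Lemma 3.2.** *Let $T$ be a smooth torus. If $\delta$ is small, every family of genus $\le1$ in $\mathcal N_\delta(T)$ has $X^1=X$ and a trivial bundle of markings.*

*Proof.* Fix knots $a_0\subset\Omega_T$ and $b_0$ on opposite sides of $T$ with positive linking number. Fix tubular neighbourhoods $S^1\times D^2$ of them away from $T$. A surface $\Sigma\in\mathcal N_\delta(T)$ has small area in these neighbourhoods, and one of its sides $\Omega$ is close in volume to $\Omega_T$. Hence most parallel copies $a$ of $a_0$ lie in $\Omega$, and most parallel copies $b$ of $b_0$ lie on the other side. All such pairs define the same marking, which gives a continuous section. ∎

The oriented planes $\Pi\subset\mathbb R^4$ form $S^2\times S^2\subset\Lambda^2_+\oplus\Lambda^2_-$. Let the two generators of $G$ act by $\Pi\mapsto\Pi^\perp$ and $\Pi\mapsto-\Pi$, that is, by $(\xi,\zeta)\mapsto(\xi,-\zeta)$ and $(\xi,\zeta)\mapsto(-\xi,-\zeta)$. The quotient is $\mathbb{RP}^2\times\mathbb{RP}^2$.

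Identify $G$ with $\mathbb Z_2\times\mathbb Z_2$ through the two antipodal maps. Every principal $G$-bundle then has two classes $\alpha,\beta\in H^1$. For $S^2\times S^2\to\mathbb{RP}^2\times\mathbb{RP}^2$ they are the standard generators.

Write points of the unit sphere as $(u,v)\in\Pi\oplus\Pi^\perp$. Let $Y\to\mathbb{RP}^2\times\mathbb{RP}^2$ be the $\mathbb{RP}^5$-bundle whose fibre consists of the nonzero functions
$$f=s(|u|^2-|v|^2)+2p\cdot u+2q\cdot v+e$$
up to scale. For $y=[f]$ put $Z_y=\{f=0\}\cap S^3$. Related polynomial families appear in [CLW].

**Lemma 3.3.** *$(Z_y)_{y\in Y}$ is a marked family, with $E$ pulled back from $S^2\times S^2$. The class $\lambda$ is nonzero on each fibre.*

*Proof.* If $s=0$, then $Z_y$ is a round sphere, a point or empty. Otherwise take $s=1$ and put $f_\mu=f+\mu(|u|^2+|v|^2-1)$. For $\mu\ne\pm1$,
$$f_\mu=(1+\mu)|u-w_1|^2-(1-\mu)|v-w_2|^2+c(\mu),$$
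where
$$w(\mu)=(w_1,w_2)=\Big(\frac{-p}{1+\mu},\frac q{1-\mu}\Big),\qquad c'(\mu)=|w(\mu)|^2-1 .$$

*The family axioms.* A critical point of $f|_{S^3}$ is a critical point in $\mathbb R^4$ of some $f_\mu$. At most four arise from $\mu\neq\pm1$. If one with $\mu=1$ lies on $Z_y$, then $q=0$ and $f_1=2|u+p/2|^2$, so $Z_y$ is a circle or a point. The case $\mu=-1$ is symmetric. This proves (F3), and (F2) is clear. By Crofton's formula $Z_y$ has area $\le Cr^2$ in any ball of radius $r$. So area cannot concentrate near points or circles, and (F1) follows.

*The genus.* Let $\bar O$ be the compact set of parameters of the form
$$(1+\mu)|u-w_1|^2-(1-\mu)|v-w_2|^2,\qquad |w|\le1,\quad |\mu|\le1 ,$$
and let $O$ be the set given by strict inequalities. Project $Z_y$ radially from $w$.

- For $y\in O$, this identifies $Z_y$ with a product torus.
- If $|w|=1$ and $|\mu|<1$, it identifies $Z_y\setminus\{w\}$ with the part of a product torus in an open hemisphere. That part is disjoint from its antipodal image in the torus, so it has genus zero.
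- If $|\mu|=1$, then $|Z_y|=0$.

Now let $y\notin\bar O$ be generic, so that $s=1$, $p,q\neq0$, and $0$ is a regular value. The critical values of $f|_{S^3}$ are the values of $c$ at the zeros of $c'$. There is one zero in $(1,\infty)$ and one in $(-\infty,-1)$. They give the nondegenerate minimum and maximum.

On $(-1,1)$ the function $c'$ is strictly convex, so it has at most two more zeros. Since $y\notin O$, the function $c$ does not vanish between them. Hence the remaining critical values have the same sign, and $Z_y$ is a sphere or empty. Genus is lower semicontinuous by (F3). Therefore $Y^1=O$, and all other members have genus zero.

*The marking.* For $y\in O$, the number $\mu$ is the unique zero of $c$ in the interval $\{c'<0\}\cap(-1,1)$. So $w$ depends continuously on $y$. The circles $(w+\Pi)\cap S^3$ and $(w+\Pi^\perp)\cap S^3$ lie on opposite sides of $Z_y$ and link once. This assigns markings equivariantly to oriented planes.

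Finally, the loop $[\cos\theta+x_1\sin\theta]$, $0\le\theta\le\pi$, exchanges the sides. ∎

## 4. Contracting a family near a torus

For smooth surfaces, results of the following kind appear in [KL, LW]. We need one for singular, possibly disconnected, surfaces.

**Proposition 4.1.** *Let $T\subset(S^3,g)$ be a smooth torus, $n\in\mathbb N$ and $\varepsilon>0$. There is $\delta>0$ such that every family of genus $\le1$ in $\mathcal N_\delta(T)$, on a polyhedron $X$ of dimension $\le n$, is homotopic to the constant family $T$ through surfaces of genus $\le1$ in $\mathcal N_\varepsilon(T)$.*

The proof uses two operations in flat coordinates, relative to a reference surface $\Gamma$. This will be first $\emptyset\subset\mathbb R^3$ and then $T\times\{0\}\subset T\times\mathbb R$. A surface is *standard* on a set if it agrees with $\Gamma$ near that set.

### Walls

Let $W\times I$ be a product region, with $W$ a compact surface with boundary and $I$ an interval. Suppose $\Sigma_{x_0}$ meets $W\times\{c\}$ transversally, away from $P(x_0)$ and $\partial W$, in a closed 1-manifold $\gamma$.

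A *movie* is an isotopy of $\gamma$ in the interior of $W$, except that at finitely many moments a circle shrinks to a point and disappears, on the model $|p|^2=a_0-a$. For $(x,s)$ near $(x_0,c)$, the slice of $\Sigma_x$ at level $s$ is a small normal graph over $\gamma$. Scale the graph function to zero and then run the movie. This gives curves $\gamma_{x,s,a}$, $a\in[0,1]$, which we make stationary near $a=0$ and $a=1$.

Fix a smooth bump function $b$ supported in $[-1,1]$, with $b(0)=1$ and $b'(s)\ne0$ for $0<|s|<1$. For $c'$ near $c$, small $\omega>0$ and $t\in[0,1]$, replace the slice at level $s$ by
$$\gamma_{x,\,s,\;t\,b((s-c')/\omega)} .$$

This is a family in $(x,t)$. New singular points occur only at $s=c'$, when $t$ is a moment of disappearance. Each annulus of $\Sigma_x$ in $W\times[c'-\omega,c'+\omega]$ is replaced by an annulus or by two discs, possibly touching at a point. So the genus is at most that of $\Sigma_x$. At $t=1$, the slices near the *wall* $\{s=c'\}$ equal the last curve of the movie.

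Area is at most the area of the projection to $W$, counted with multiplicity, plus the integral of the slice lengths. So the added area is at most twice the area swept by the movie, plus an error. The error is as small as we like if $\omega$ and the neighbourhood of $(x_0,c)$ are small.

To globalize, suppose that for each $x_0$ we have chosen a level and a movie in each of $q$ fixed disjoint intervals of one coordinate. Refine the resulting neighbourhoods to a finite open cover $\{U_i\}$ of $X$ of multiplicity $\le n+1$. Choose continuous $t_i:X\to[0,1]$, supported in $U_i$, such that the interiors of the sets $\{t_i=1\}$ cover $X$. Choose all the centres $c'$ distinct and all the slabs disjoint. Now perform the operations simultaneously with $t=\tau t_i(x)$, $0\le\tau\le1$.

At most $(n+1)q$ operations affect any one surface. Each wall $j$ has a closed *active set* $X_j=\{t_i=1\}$, where $U_i$ is the open set to which it belongs.

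### Boxes

Suppose $\Sigma$ is standard on the boundary of a rectangular box, which is centred on $\Gamma$ if $\Gamma\ne\emptyset$. Shrink the contents of the box towards its centre by the factor $1-t$, and fill the rest with $\Gamma$. At $t=1$ keep just $\Gamma$ and the centre. This is the Alexander trick. It takes families to families and does not increase genus.

Suppose walls have been constructed in each coordinate direction to be used, $N_0$ of them in total. Call a set of walls *full* if it contains a wall from every interval in every such direction. Choose continuous $a_j:X\to[0,1]$, vanishing outside $X_j$, such that $\{j:a_j(x)=1\}$ is always full. For a full set $J$ put
$$\rho_J(x)=\Big(\min_{j\in J}a_j(x)-\max_{j\notin J}a_j(x)\Big)_+ ,$$
where an empty maximum is $0$. For fixed $x$, the sets with $\rho_J(x)>0$ are nested and consist of active walls. There are at most $N_0$ of them, and $\sum_J\rho_J(x)=1$.

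The *box step* goes through the sets $J$ in order of decreasing cardinality. For each one it runs the Alexander trick, up to time $\min(1,N_0\rho_J(x))$, in specified boxes cut out by $J$. Finer partitions come first, so standardness on the walls needed later is preserved. For each $x$, at least one trick runs to time $1$.

### Proof of Proposition 4.1

Fix a small $\zeta>0$.

**Step 1: moving into the $\zeta$-neighbourhood of $T$.** Project stereographically from a point of $T$, and take $\Gamma=\emptyset$. The sets
$$Q_i=\{\operatorname{dist}_g(\cdot,T)\ge(i+1)\zeta/7\},\qquad 0\le i\le5,$$
are compact in $\mathbb R^3$. Choose $h>0$ so that the Euclidean $10h$-neighbourhood of $Q_{i+1}$ lies in $Q_i$. Cover the projection of $Q_0$ to each axis by $q$ consecutive intervals of length $h$. Let $\kappa$ bound the Euclidean areas of $\Sigma_x\cap Q_0$. We may take $\kappa\to0$ as $\delta\to0$.

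For $k=1,2,3$ we construct walls normal to the $k$-th axis. After round $k$, the surface $\Sigma_x$ will miss the part in $Q_k$ of every wall active at $x$.

Given $x_0$, the coarea formula gives in each interval a regular level whose slice has length $\le2\kappa/h<h$ in $Q_0$. The components of this slice that meet $Q_k$ are circles bounding discs in $Q_{k-1}$. Let $W$ be a thin neighbourhood of these discs. The movie shrinks all circles in $W$ through their discs, innermost first. By the isoperimetric inequality it sweeps area at most $(2\kappa/h)^2$. Outside $W$ the slice misses $Q_k$, and so do nearby slices by (F2).

An earlier wall that is active at $x_0$ misses these circles, and hence their discs. We choose $W$ disjoint from it. We also choose the neighbourhood of $x_0$ disjoint from the active sets of the other earlier walls. This completes the round. The new value of $\kappa$ still tends to zero with $\delta$.

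Now apply the box step to the boxes that meet $Q_4$. They have sides $\le2h$, so they lie in $Q_3$, and the surface misses their boundaries. Euclidean area does not increase.

For each $x$, the boxes of the coarsest partition that meet $Q_5$ lie in $Q_4$. So their contents are reduced to finitely many points. Delete the points lying in $\operatorname{int}Q_5$. Keeping them at time $0$ and omitting them at positive times is a homotopy.

All surfaces now lie in the $\zeta$-neighbourhood of $T$. Throughout this step, nothing changed outside $Q_0$ and the area in $Q_0$ stayed small. By the isoperimetric inequality, the homotopy lies in $\mathcal N_{\delta'}(T)$, where $\delta'\to0$ as $\delta\to0$.

**Step 2: contracting to $T$.** Use normal coordinates $T\times(-\zeta,\zeta)$, with flat coordinates $\theta=(\theta_1,\theta_2)$ on $T=\mathbb R^2/\mathbb Z^2$. Take $\Gamma=T\times\{0\}$.

For small $\delta'$ our surfaces separate the two ends of this neighbourhood. So the number $n_\Sigma(\theta)$ of points of $\Sigma$ over $\theta$ is at least one. By the area formula,
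$$e(\Sigma):=\int_T(n_\Sigma-1)\,d\theta\le C(\zeta+\delta'),$$
where $C$ depends only on $T$ and $g$.

We construct walls $\{\theta_k=c\}$ for $k=1,2$, using two disjoint intervals of length $1/3$. Since $e$ is small, each interval has a regular level whose annulus contains a vertical segment meeting $\Sigma_{x_0}$ exactly once. The slice separates the two boundary circles of this annulus, so it has exactly one essential circle. The movie shrinks the other circles, innermost first, and then isotopes the essential circle to the core.

In the second round, the slice is standard on vertical strips around the earlier walls that are active at $x_0$. The discs miss these strips. Between consecutive strips, the essential circle is an arc in a rectangle, and it can be straightened relative to the boundary. So the movie can be chosen stationary on the strips. As in Step 1, we keep the neighbourhood of $x_0$ away from the other active sets. Then each surface ends up standard on all its active walls.

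A wall operation increases $e$ by at most the integral of its slice lengths, which is $O(\omega)$. We choose the slabs so thin that the total increase is less than $\zeta$.

Now apply the box step to all boxes of the form (rectangle)$\times[-\zeta,\zeta]$. Each trick multiplies $e$ by $(1-t)^2$, and the final surface is $T$. Call the homotopy constructed in this step $H$.

**Step 3: area control.** Let $\sigma_r(\theta,z)=(\theta,rz)$ for $0<r\le1$. Then
$$|\sigma_r\Sigma|\le(1+C\zeta)|\Sigma|,\qquad |\sigma_r\Sigma|\le(1+C\zeta)\big(|T|+Ce(\Sigma)\big)+Cr|\Sigma| .$$
The areas in $H$ are bounded, so we can fix $r$ for which the last term is less than $\zeta$ throughout $H$. Replace $H$ by the homotopy that first applies $\sigma_s$, with $s$ decreasing from $1$ to $r$, and then follows $\sigma_rH$.

Its areas are at most $|T|+C(\zeta+\delta')$. Its sides differ from those of $T$ only within distance $\zeta$ of $T$. Choosing first $\zeta$ and then $\delta$ small finishes the proof. ∎

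## 5. Counting tori below an area threshold

**Theorem 5.1.** *Let $g$ be a metric on $S^3$ with $|Z_y|<\Lambda$ for all $y\in Y$, and with no stable minimal sphere of area $\le\Lambda$. Then (i) and (ii) hold for the minimal tori of area $\le\Lambda$.*

In this section, "sphere" and "torus" mean minimal ones of area $\le\Lambda$. By (M5), spheres and tori subconverge smoothly, also along metrics converging to $g$. So the hypothesis of the theorem is open, and there are finitely many tori if all are nondegenerate. We may therefore assume that there are finitely many tori.

### 5.1. Reductions

**Lemma 5.2.** *For $L\le\Lambda$, every element of $\mathcal W_{L,1}$ is a torus with multiplicity one or a multiple of a sphere.*

*Proof.* Otherwise it contains a sphere $S$ and another component $\Gamma$. The region between them has minimal boundary, and $S$ is not null-homologous in it. Minimizing area in the isotopy class of $S$ in this region [MSY] gives a stable minimal sphere of area $\le|S|$, a contradiction. ∎

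Call a metric satisfying the hypothesis of Theorem 5.1 *regular* if:

- it has finitely many spheres and tori;
- the spheres are nondegenerate;
- no integer multiple of the area of a sphere is the area of a torus or of another sphere.

**Lemma 5.3.** *There are regular metrics arbitrarily close to $g$ that agree with $g$ near its tori and have no other tori.*

*Proof.* This is [CL, Proposition 6.1] with an area cutoff, and we recall the argument. By unique continuation, no sphere lies in the union of the tori. By compactness, this union has a neighbourhood $U$ such that no sphere of any nearby metric lies in $\bar U$.

Consider nearby conformal metrics equal to $g$ on $U$. Their tori lie in $U$ by compactness, so they are the tori of $g$.

A nonzero Jacobi field $\phi$ on a sphere $S$ does not vanish identically off $\bar U$. So $\int_S\phi\,\partial_\nu f\neq0$ for some conformal variation $f$ supported off $\bar U$. This is the transversality condition in White's bumpy metric argument ([W2, W5], [CL, §6]). Hence for a generic such metric the spheres are nondegenerate, and so finite in number.

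Finally, choose on each sphere a point outside $\bar U$ and the other spheres. Conformal changes near these points, with zero normal derivative along the spheres, keep the spheres minimal and vary their areas independently. Small changes create no new spheres. A generic small change is regular. ∎

So we may assume that $g$ is regular. Call the areas of spheres and tori *critical levels*. By (M1) and Lemma 5.2, any width in $(0,\Lambda]$ of a family of genus $\le1$ is a critical level. At a critical level $L$, the set $\mathcal W_{L,1}$ consists either of one sphere or of finitely many tori, all with multiplicity one.

### 5.2. A filtration

A *cycle below $L$* is a marked family on a space $X$, together with a singular cycle $z$ in $X$. We require that on each simplex of $z$, either all surfaces have genus zero or all have area $<L$.

Let $R_d$ be the space of homogeneous polynomials of degree $d$ in two variables over $\mathbb Z_2$. The *label* of a $(d+5)$-dimensional cycle is the functional
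$$R_d\ni p\longmapsto\langle\lambda^5p(\alpha,\beta),z\rangle .$$
Let $V_d(L)\subset R_d^*$ be the set of labels of cycles below $L$. It is a subspace, by taking disjoint unions, and it increases with $L$. By compactness, $V_d(L)=\bigcup_{L'<L}V_d(L')$.

We may pull back to the complex formed by the simplices of $z$. So we may assume that $X=A\cup K$ is a union of polyhedra, with genus zero on $A$ and area $<L$ on $K$.

**Lemma 5.4.** *For $d=0,1,2,3,4$, we have $\dim V_d(\Lambda)\ge1,2,3,2,1$ respectively. For small $L$, we have $V_d(L)=0$.*

*Proof.* For $0\le i,j\le2$, let $Y_{ij}$ be the part of $Y$ over $\mathbb{RP}^i\times\mathbb{RP}^j$. By Lemma 3.3, $\lambda^5$ evaluates to $1$ on the fibres. So the label of $[Y_{ij}]$ is $1$ on $\alpha^i\beta^j$ and $0$ on the other monomials of that degree. This proves the first claim.

If $L$ is small, the surfaces over $K$ have round area less than $1$. Apply (M1) in the round metric to the genus zero family on $A$, relative to $A\cap K$. Minimal spheres there are equators, which are unstable and meet one another. So the relative width is at most $4\pi$. After an isotopy trivial on $K$, all round areas are less than $2\pi^2$. Thus $\lambda^5=0$ by (M6). This argument is from [CL, §3.5]. ∎

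Suppose the family on $K$ has width $w$. Isotopies on $K$ extend to $X$ and preserve genus and labels, so the label lies in $V_d(L')$ for every $L'>w$. Since $w$ is zero or a critical level, $V_d$ can jump below $\Lambda$ only at critical levels. Write $V_d(L^+)$ for its value just above $L$.

**Proposition 5.5.** *Let $L<\Lambda$ be a critical level.*

*(a) If $L$ is the area of a sphere, then $V_d(L^+)=V_d(L)$.*

*(b) If $L$ is the area of a torus, $d\geq 1$ and $\ell\in V_d(L^+)$, then $\ell(\alpha\,\cdot)$ and $\ell(\beta\,\cdot)$ lie in $V_{d-1}(L)$.*

*(c) If the tori of area $L$ are nondegenerate, then $\dim V_d(L^+)/V_d(L)$ is at most the number of them that have index $d+5$.*

The local Morse-theoretic step follows the pattern of [MMN, LW].

*Proof.* Take $\ell\in V_d(L^+)\setminus V_d(L)$, represented by $z$ on $X=A\cup K$. The width on $K$ must be $L$. Let $\Gamma_j$ be the elements of $\mathcal W_{L,1}$.

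Apply (M2), extend the isotopy to $X$, and subdivide $K$ finely. Then $K=K'\cup C$, where the area is $<L$ on $K'$, and $C=\bigsqcup C_j$ with $\Sigma_x\in\mathcal N_\delta(\Gamma_j)$ on $C_j$. Here $\delta$ can be taken arbitrarily small while $\dim K$ and the constants $m,N$ of (M3) stay fixed.

*Part (b).* By Lemma 3.2, $\alpha$ and $\beta$ vanish on $C$, so they lift to $H^1(X,C)$. By excision, $z\frown\alpha$ and $z\frown\beta$ are represented in $A\cup K'$. They are cycles below $L$ with the required labels. If instead $\ell\in V_d(L)$, the same argument applies with $C$ empty.

*Preparation for (a) and (c).* Let $\Gamma=\Gamma_j$ be nondegenerate of index $k_j$, and take $F_v$ from (M4). Choose $\varepsilon,\varepsilon_1>0$, depending only on $\Gamma$, such that for every $\Sigma\in\mathcal N_\varepsilon(\Gamma)$ the function $A_\Sigma(v)=|F_v\Sigma|$:

- is strictly concave;
- has maximum at least $L$;
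- is less than $L-\varepsilon_1$ on $\partial D^{k_j}$.

This is possible because $A_\Sigma$ depends continuously in $C^2$ on the varifold $\Sigma$. Take $\delta<\varepsilon$.

For $x\in C_j\cap K'$ we have $A_{\Sigma_x}(0)<L$, so $\nabla A_{\Sigma_x}(0)\neq0$. (If $k_j=0$, this set is empty.) Put
$$v(x)=-\nabla A_{\Sigma_x}(0)/|\nabla A_{\Sigma_x}(0)|,$$
and extend $v$ continuously to a map $C_j\to D^{k_j}$. Consider the homotopy $F_{tv(x)}\Sigma_x$ on $C_j$. Over $C_j\cap K'$ its area decreases, by concavity, and ends below $L-\varepsilon_1$. Continue it as follows.

- If $\Gamma$ is a sphere, apply (M3) to $F_{v(x)}\Sigma_x$, with $\mathcal S=\{F_v\Gamma\}$ and area error $\varepsilon_1/2$.
- If $\Gamma$ is a torus, use $F_{v(x)}H(x,t)$, where $H$ is the contraction in $\mathcal N_\varepsilon(\Gamma)$ from Proposition 4.1. Make it stationary near $t=1$.

In both cases genus is nonincreasing in time; in the second it is constantly one, by Lemma 3.2. So we obtain a marked family on $X\cup(C\times[0,1])$. This space deformation retracts onto $X_<\cup(C\times\{1\})$, where
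$$X_<=A\cup K'\cup\big((C\cap(A\cup K'))\times[0,1]\big).$$
The polyhedron $X_<$ is the union of a subpolyhedron with genus zero and one with area $<L$. Replace $z$ by a homologous simplicial cycle in $X_<\cup(C\times\{1\})$.

*Part (a).* Here the surfaces over $C\times\{1\}$ have genus zero. So $\ell\in V_d(L)$, a contradiction.

*Part (c).* Here the family on $C_j\times\{1\}$ is the pullback by $v$ of the fixed family $F_v\Gamma_j$ on $D^{k_j}$. Attach $X_<$ to these discs along $v:(C_j\cap K')\times\{1\}\to\partial D^{k_j}$. The family descends to the resulting space, because the homotopy is stationary near $t=1$. So does $E$, because near the discs it is the bundle of markings.

Up to homology, the image of $z$ is a chain below $L$ plus $\sum_jn_j[D^{k_j}]$. Here $[D^{k_j}]$ is a fixed fundamental chain, and $n_j=0$ unless $k_j=d+5$.

Take more labels than there are tori of area $L$ and index $d+5$. Some nontrivial sum of them has all coefficients $n_j$ equal to zero. Glue the corresponding spaces along the discs. The disc chains cancel, so this sum lies in $V_d(L)$. ∎

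### 5.3. Proof of Theorem 5.1

Statement (ii) follows from Lemma 5.4 by summing (a) and (c) over the critical levels.

For (i), put $c_d=\inf\{L:V_d(L)\ne0\}$ for $0\le d\le4$. By Lemma 5.4 and (a), $c_d<\Lambda$ is the area of a torus. If $d\ge1$ and $0\ne\ell\in V_d(c_d^+)$, then $\ell(\alpha\,\cdot)$ or $\ell(\beta\,\cdot)$ is nonzero. By (b), $V_{d-1}(c_d)\ne0$. Hence
$$c_0<c_1<c_2<c_3<c_4 .$$

The numbers $c_d$ depend continuously on the metric, since only the area bound in their definition involves it. By the density of bumpy metrics and Lemma 5.3, there are regular metrics $g_i\to g$ whose tori are nondegenerate. By (c), $g_i$ has a torus of area $c_d(g_i)$ and index $d+5$. A subsequence converges smoothly to a torus $T_{d+5}$ of area $c_d$. Convergence of the Jacobi eigenvalues gives the index inequalities. ∎

## 6. Balls with stable boundary

Let $(B,g)$ be as in Theorem B. We may regard it as a domain in a Riemannian three-sphere.

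**Lemma 6.1.** *$B$ contains a ball that is bounded by a strictly stable minimal sphere and has no stable minimal sphere in its interior.*

*Proof.* Otherwise Alexander's theorem gives balls $B_i$ with $B_{i+1}\subset\operatorname{int}B_i$ and stable minimal boundaries $S_i$. The $S_i$ have uniformly bounded curvature [Sc]. For $j>i$, the volume of $D=B_i\setminus\operatorname{int}B_j$ tends to zero as $i\to\infty$, uniformly in $j$.

Nearby sheets of $\partial D$ are almost parallel graphs. So for a fixed small $\epsilon$, if an inward normal segment of length $\epsilon$ does not meet $\partial D$ again, the ball of radius $\epsilon/10$ about its midpoint lies in $D$. For large $i$ this is impossible. Thus every inward normal from $S_i$ returns to $\partial D$ within distance $\epsilon$, almost orthogonally.

These segments define a local diffeomorphism $S_i\times[0,1]\to D$ taking boundary to boundary, which is therefore a covering. It maps $S_i\times\{1\}$ onto $S_j$ with derivative bounded by $2$. Hence $|S_j|\le4|S_i|$ for all $j>i$.

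By (M5), a subsequence converges to a multiple of a minimal sphere in $B$. If the multiplicity exceeds one, this sphere is stable and degenerate. If it is one, the sphere is a smooth limit of distinct stable minimal spheres, so again it is stable and degenerate. This is a contradiction. ∎

Replace $B$ by this ball, and put $S=\partial B$.

### 6.1. Closing up the ball

Move $S$ with normal speed given by its first Jacobi eigenfunction, and follow the normals of the resulting foliation. This gives a collar $S\times[-\tau,0]\subset B$, with $S=\{t=0\}$ and $g=\phi^2dt^2+h_t$. By strict stability, the function
$$\mu=\partial_t\log dA_{h_t}$$
is negative for $-\tau\le t<0$ and zero at $t=0$.

Identify $S$ with the unit sphere $(S^2,h)$. Extend $g$ to a metric $\bar g$ of the same form on $B\cup(S\times[0,\infty))$, with $\bar g=dt^2+h$ for $t\ge1$. This also extends $\mu$, which vanishes for $t\geq1$.

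For $R\ge3$, let $M_R\cong S^3$ be obtained from $B\cup(S\times[0,R+1))$ by adding a tip, with polar radius $R+1-t$.

Fix a smooth $\chi:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,-1]$ and $0$ on $[0,\infty)$. For $k>1/\tau$, define $w$ to vanish off $\{t>-1/k\}$ and to satisfy
$$\partial_tw=-(1-\chi(kt))(\mu+R^{-2}).$$
Put $g_{k,R}=e^w\bar g$ up to $t=R$. The logarithmic derivative of the area element of the slices becomes
$$\chi(kt)\mu-(1-\chi(kt))R^{-2}<0 .$$
The function $w$ is bounded there independently of $k$ and $R$.

Continue the metric over $[R,R+1)$ in the form $\psi^2dt^2+e^wh$. We require that $\partial_tw<0$, that $\psi$ is uniformly bounded, and that $\psi=1$ and $e^w=(R+1-t)^2$ near the tip. The resulting smooth metrics on $M_R$ have the following properties.

1. $g_{k,R}\le C\bar g$ away from the tip, with $C$ independent of $k$ and $R$.
2. For $-\tau\le t_0<R+1$, the ball $\{t\ge t_0\}$ is strictly mean convex.
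3. $\|w\|_{C^1(B)}\le C(k^{-1}+R^{-2})$, because $\mu=0$ on $S$.
4. As $R\to\infty$, the metrics converge locally smoothly to a metric $g_k$. It is translation invariant for $t\ge1$, and its slices $\{t=t_0\}$, $t_0\geq0$, are minimal.

### 6.2. The uniform area bound

The next argument is related to Guth's bend-and-cancel construction [Gu]. It uses one diffeomorphism and no cancellation, so it preserves genus.

**Lemma 6.2.** *There is $\Lambda$ such that, for all $k$ and $R$, some diffeomorphism $\Psi:S^3\to M_R$ satisfies $|\Psi(Z_y)|_{g_{k,R}}<\Lambda$ for every $y\in Y$.*

*Proof.* By property 1, it suffices to bound the $\bar g$-areas away from the tip.

In stereographic coordinates, $Z_y$ is the zero set of a nonzero polynomial of degree $\le4$. Compose it with the diffeomorphism
$$(x_1,x_2,x_3)\mapsto(x_1,\;x_2+x_1^5,\;x_3+x_1^{25}).$$
Distinct monomials of degree $\le4$ restrict to distinct powers of $x_1$ on the $x_1$-axis. So in the new chart $Z_y=\{F_y=0\}$, where $\deg F_y\le100$ and *$F_y$ has only finitely many zeros on that axis*.

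Use polar coordinates $(r,\xi)$ in this chart, and let $\xi_0$ be the direction of the axis. By the disc theorem, there is a diffeomorphism $S^3\to M_3$ given on $\{r\le3\}$ by $(r,\xi)\mapsto(\xi,\,t=4-r)$. The parts of the $Z_y$ outside $\{r\le3\}$ have uniformly bounded area, and we leave them unchanged. On $\{0<r\le3\}$ the metric $\bar g$ is $dr^2+h$.

Let $\delta_\kappa:S^2\to S^2$ be the dilation $z\mapsto\kappa z$, in a stereographic coordinate with $z(\xi_0)=0$. Fix a $C^1$ piecewise polynomial function $b:(0,3)\to[0,1]$ of compact support, with $b=1$ on $[1,2]$. For $\kappa\ge1$ put
$$\Theta_\kappa(r,\xi)=\big(r,\ \delta_{1+(\kappa-1)b(r)}\xi\big).$$

The sets $\Theta_\kappa(Z_y)\cap\big((0,3]\times S^2\big)$ are semialgebraic, of dimension $\le2$ and of complexity independent of $y$ and $\kappa$. They lie in a fixed bounded subset of $\mathbb R^4$. By Crofton's formula (see [YC, Chapter 5]), their areas are at most a constant $C_0$. Likewise their slices at level $r$ have length $l_{y,\kappa}(r)\le C_0$ whenever $F_y(r\xi_0)\ne0$.

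We claim that
$$\sup_{y\in Y}\int_1^2l_{y,\kappa}(r)\,dr\longrightarrow0\qquad(\kappa\to\infty).\tag{$*$}$$
Let $y_i\to y$ and $\kappa_i\to\infty$. For all but finitely many $r\in[1,2]$ we have $F_y(r\xi_0)\ne0$. For such $r$, the slices of $Z_{y_i}$ eventually avoid a fixed neighbourhood of $\xi_0$. Off that neighbourhood $|d\delta_{\kappa_i}|\to0$ uniformly, so $l_{y_i,\kappa_i}(r)\to0$. Dominated convergence and the compactness of $Y$ give $(*)$.

Now map $M_3$ to $M_R$ by stretching $t\in[2,3]$ onto $[2,R]$, with derivative at most $2R$, and translating the part $t\ge3$. On a surface $\Sigma$, the Jacobian of this stretch is at most $1+2R|\nabla^\Sigma t|$. By the coarea formula, the image of $\Theta_\kappa(Z_y)\cap\{0<r\le3\}$ has area at most
$$C_0+2R\int_1^2l_{y,\kappa}(r)\,dr .$$
By $(*)$, this is at most $C_0+1$ for all $y$ once $\kappa$ is large, depending on $R$.

Finally, replace $b$ by a $C^1$-close smooth function of compact support. This makes $\Theta_\kappa$ smooth and at most doubles the areas. ∎

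### 6.3. Confinement

We use the following maximum principle ([SW], [W4, Theorem 4]). If the support of a stationary integral varifold lies on one side of a connected closed minimal surface and touches it, then that surface is a connected component of the support.

**Lemma 6.3.** *There are $k$ and $R$ such that every connected $g_{k,R}$-minimal surface of area $\le\Lambda$ lies in $B\setminus\{t\ge-1/k\}$.*

*Proof.* By property 2, no minimal surface lies in $\{t>-\tau\}$, as one sees at a minimum point of $t$. So each one meets the compact core $B_0=B\setminus\{t>-\tau\}$.

Fix $k$. We first show that for large $R$ the surfaces in question lie in $\operatorname{int}B$. Otherwise, take a sequence of them with $R\to\infty$ that meet $\{t\ge0\}$. The regions $\{t\le R-1\}$ have uniformly bounded geometry. So the monotonicity formula and connectedness confine the surfaces to a fixed compact set.

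A subsequence converges to a $g_k$-stationary integral varifold, and in the Hausdorff sense to its support. This support is connected and meets $B_0$. The maximum $t_1$ of $t$ on it is nonnegative, so the slice $\{t=t_1\}$ is minimal by property 4. The maximum principle makes this slice a component of the support, a contradiction.

Choose such an $R=R(k)\ge k$ for each $k$. Suppose that for infinitely many $k$, one of the surfaces, $\Sigma_k\subset\operatorname{int}B$, meets $\{t\ge-1/k\}$. The change of metric on $B$ is conformal. So the $g$-mean curvature of $\Sigma_k$ is at most $|\nabla w|$ in absolute value, and this tends to zero by property 3.

By Allard's compactness theorem and monotonicity, a subsequence converges to a $\bar g$-stationary integral varifold. Its support is connected, lies in $B$, and meets both $B_0$ and $S$. This again contradicts the maximum principle. ∎

### 6.4. Proofs of the main theorems

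*Proof of Theorem B.* Take $\Lambda$ from Lemma 6.2, then $k$ and $R$ from Lemma 6.3, and then $\Psi$ from Lemma 6.2. Every connected $g_{k,R}$-minimal surface of area $\le\Lambda$ lies in an open subset of $\operatorname{int}B$ on which $g_{k,R}=g$. It is therefore $g$-minimal, with the same area, index and nullity.

By the choice of $B$ in Lemma 6.1, none of these surfaces is a stable sphere. So Theorem 5.1 applies to $\Psi^*g_{k,R}$, and the tori it produces are $g$-minimal tori in $\operatorname{int}B$. ∎

*Proof of Theorem A and the Corollary.* If $g$ has no stable minimal sphere, apply Theorem 5.1 with any $\Lambda>\max_y|Z_y|$. Otherwise $g$ has a strictly stable minimal sphere, which bounds two balls by Alexander's theorem. Apply Theorem B to each of them. ∎
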